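\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\alg{\mathrm{alg}}
\def\trdeg{\operatorname{trdeg}}
\def\SL{\operatorname{SL}}
\def\im{\operatorname{Im}}

\begin{document}

\title{The planar three-body problem is irreducible}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
It is proved that the planar three-body problem, with arbitrary positive masses, is irreducible in the sense of Painlev\'e. Once the classical integrals have been used, its general solution cannot be obtained from linear equations, abelian functions and equations of lower order, whatever algebraic change of time is made. In fact the reduced system is \emph{minimal} and \emph{trivial} (in the sense of model theory). The same holds for $n$ bodies in the plane with almost any masses.
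\end{abstract}

\maketitle

\section{Introduction}

\noindent
Newton's equations for $n\geq 3$ point masses in the plane form a system of order $4n$. Passing to the centre of mass, fixing the energy $h$ and the angular momentum $c$, and dividing by rotations, one is left with an algebraic vector field on a variety $X_{h,c}$ of dimension $4n-7$. Eliminating the time lowers the order to $4n-8$. For three bodies this is the classical reduction to order four (see~\cite[Chapter~XIII]{whittaker}), and it is an old question whether one can go any further. The notion that makes the question precise is Painlev\'e's \emph{irreducibility}~\cite{painleve,umemura}: an equation is irreducible if its general solution cannot be reached by successively solving linear equations of any order, applying abelian functions, and solving arbitrary algebraic differential equations of lower order. Model theory supplies a strong form of irreducibility, called \emph{minimality} (see Section~\ref{preliminaries}, and~\cite{nagloopillay} for a comparison).

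What is known about the $n$-body problem concerns first integrals. Bruns showed that there are no new algebraic ones~\cite{bruns,tosel}, and Poincar\'e treated analytic integrals that depend on a small mass~\cite{poincare}. Meromorphic non-integrability of the planar three-body problem is due to Tsygvintsev~\cite{tsygvintsev} and to Boucher and Weil~\cite{boucherweil}. Maciejewski, Przybylska and Combot~\cite{mpc} proved non-integrability of the planar $n$-body problem on every level with $(h,c)\neq(0,0)$. Results of this kind do not exclude a reduction, since a system that is linear in suitable co-ordinates, or that splits into systems of order two, can be non-integrable. To our knowledge irreducibility has not been established for any $n\geq 3$ and any masses.

We prove the following (Theorem~\ref{main} and Corollary~\ref{motions}).
\emph{Suppose that $n=3$ and the masses are arbitrary, or that $n\geq 4$ and the masses are algebraically independent. Then for almost every initial condition, a mutual distance $r_{ij}(t)$ satisfies no algebraic differential equation of order less than $4n-7$ over any differential field $F\supseteq\C$ over which it is transcendental. No algebraic change of time reduces the problem to linear equations, abelian functions and equations of order less than $4n-8$. Any algebraic dependence among several such motions is already a dependence between two of them.}

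The model-theoretic step parallels the one used by Moosa, Moraru and Toma~\cite{mmt} for Inoue surfaces. They control the subvarieties of all cartesian powers of a manifold through the Zilber trichotomy, ruling out its non-trivial cases by a geometric property of the manifold itself. For them that property is the failure to be of K\"ahler-type. For us it is the size of the holonomy of one complex orbit. The combination of the trichotomy with linearisation appears in Jaoui's work on generic vector fields~\cite{jaoui}. Bounding the transcendence degree of a flow from below along a special orbit, and deducing irreducibility from such a bound, are ideas of Casale~\cite{casaleP1,casaleMR} and of Casale and Weil~\cite{casaleweil}, building on~\cite{mrs}. Variational equations along homothetic orbits have long been used to prove non-integrability, see~\cite{yoshida,combot}. The main new ingredients here are an obstruction at order four that does not involve the higher derivatives of the potential (Lemma~\ref{quartic}), and a complex triangle that is non-resonant for all positive masses at once (Lemma~\ref{triangle}).

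\smallskip

Throughout, differential fields are subfields of a fixed large differentially closed field of characteristic zero, and \emph{independent} means algebraically independent.

\bigskip
\section{Preliminaries}
\label{preliminaries}

\noindent
Let $k$ be an algebraically closed differential field and $K/k$ a differential field extension of finite transcendence degree $e>0$. We call $K/k$ \emph{minimal} if $\trdeg(FK/F)$ is $0$ or $e$ for every differential field $F\supseteq k$. We call it \emph{almost internal} (to the constants) if there are a differential field $F\supseteq k$, of finite transcendence degree over $k$ and independent from $K$ over $k$, and constants $\varphi_1,\dots,\varphi_e\in FK$, such that $K$ is algebraic over $F(\varphi_1,\dots,\varphi_e)$. These are the usual notions~\cite{gst} applied to the type of a transcendence basis of $K/k$.

Almost internality is preserved by base change and by passing to subextensions. It holds for Kolchin's strongly normal extensions, which include those obtained by solving linear equations or by applying abelian functions. Adjoining $\varphi_1$ to $F$ shows that an almost internal extension with $e\geq 2$ is not minimal.

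We need the following two consequences of the Zilber trichotomy.

\begin{fact}
\label{trichotomy}
Let $k$ be an algebraically closed differential field.
\begin{itemize}
\item[(a)]
Suppose $K/k$ has finite positive transcendence degree and no algebraically closed differential field lies strictly between $k$ and $K^{\alg}$. Then $K/k$ is minimal or almost internal.
\item[(b)]
(Triviality) Suppose the derivation is zero on $k$, and $K_1,\dots,K_s$ are minimal extensions of $k$, each of transcendence degree at least two. If they are pairwise independent over $k$ then they are independent over $k$.
\end{itemize}
\end{fact}

\begin{proof}
Part~(a) is Proposition~2.3 of~\cite{moosapillay} together with the theorem that a minimal type which is not locally modular is non-orthogonal to the constants~\cite{hs,pillayziegler}. The deduction is written out in the proof of~\cite[Proposition~3.5]{fjm}. The types in~(b) are geometrically trivial by~\cite{hs}, see~\cite[Section~5]{cfn}. Realisations of non-orthogonal trivial types over $k$ can be replaced by interalgebraic realisations of a single type~\cite[Corollary~2.5.5]{gst}, and~(b) follows.
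\end{proof}

Now fix positive masses $m_1,\dots,m_n$ and put $k_0=\Q(m_1,\dots,m_n)^{\alg}$. On the space of $q\in(\C^2)^n$ with $\sum m_iq_i=0$ we use the \emph{bilinear} form $\langle q,q'\rangle=\sum m_i\,q_i\cdot q_i'$. We write $|q|^2=\langle q,q\rangle$, and $J$ for rotation by a right angle. Let $\Sigma$ be the variety of those $q$ with $|q|^2\neq 0$, together with nonzero square roots $r_{ij}$ of $(q_i-q_j)\cdot(q_i-q_j)$. It is irreducible, as these quadratic forms are independent modulo squares. Newton's equations on $\Sigma$ are
$$\ddot q=\nabla U(q),\qquad U=\sum_{i<j}\frac{m_im_j}{r_{ij}}.$$
Let $X_{h,c}$ be the quotient by $\operatorname{SO}_2(\C)$ of the set where $\frac12|\dot q|^2-U=h$ and $\langle Jq,\dot q\rangle=c$. That set is fibred over $\Sigma$ in irreducible quadrics, so $X_{h,c}$ is irreducible. Its dimension is $2g+1$, where
$$g=2n-4.$$
Newton's equations induce a vector field $v$ on $X_{h,c}$, that is, a derivation of $\C(X_{h,c})$.

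A \emph{central configuration} is a point $q_*\in\Sigma$ with $\nabla U(q_*)=-q_*$. It need not be real. The Hessian of $U$ at $q_*$ has the eigenvectors $q_*$ and $Jq_*$, with eigenvalues $2$ and $-1$. It therefore preserves their orthogonal complement $E$, which has dimension $g$. If $\lambda_1,\dots,\lambda_g$ are its eigenvalues on $E$, put
$$a_i=2(\lambda_i+1),\qquad \nu_i=\sqrt{1+4a_i}.$$
When the $\lambda_i$ are distinct, $E$ has an orthonormal basis of eigenvectors, and we write $(J_{ij})$ for the matrix of $J$ in this basis.\begin{definition}
\label{good}
A central configuration is \emph{good} if it is defined over $k_0$ and:
\begin{itemize}
\item[(a)]
no $\nu_i$ is an integer, no $\nu_i\pm\nu_j$ with $i\neq j$ is an integer, and no $\nu_i\pm\nu_j\pm\nu_l$ with $i,j,l$ not all equal is an odd integer;
\item[(b)]
the graph on $\{1,\dots,g\}$ is connected in which $i\neq j$ are joined unless
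\begin{equation}
\label{coupling}
1+3J_{ij}^2=\frac34(a_i+a_j)-\frac{a_i^2+a_ia_j+a_j^2}{2(a_i-a_j)^2}.
\end{equation}
\end{itemize}
\end{definition}

By~(a), the $a_i$ are distinct and nonzero.

We next write the equations near a good central configuration, assuming $h\neq 0$. After a change of the unit of length, which multiplies $U$ by an element of $k_0$, we may assume $|q_*|^2=U(q_*)=1$. After a Kepler scaling we may also assume $h=\frac12$. These operations preserve the $\lambda_i$, multiply $v$ by a constant, and multiply $hc^2$ by a nonzero element of $k_0$.

Write $q=r\,e^{\theta J}(q_*+x)/\sqrt{1+|x|^2}$ with $x=(x_1,\dots,x_g)\in E$. The kinetic metric becomes $dr^2+r^2\gamma+r^2(d\theta+A)^2$, where
$$\gamma=\frac{|dx|^2}{1+|x|^2}-\frac{\langle x,dx\rangle^2+\langle Jx,dx\rangle^2}{(1+|x|^2)^2},\qquad A=\frac{\langle Jx,dx\rangle}{1+|x|^2}.$$
The potential becomes $V(x)/r$, where
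$$V(x)=U(q_*+x)\sqrt{1+|x|^2}=1+\tfrac14\sum a_ix_i^2+V_3+V_4+\cdots.$$
Let $w$ and $y$ be the momenta conjugate to $r$ and $x$. Put $z=(x,y)$, $s=w^2-1$ and $T=\gamma^{-1}(y-cA)+c^2$. The energy equation $\frac12w^2+\frac{T}{2r^2}-\frac Vr=\frac12$ is solved by
\begin{equation}
\label{hamiltonian}
r=H(w,z;c):=\frac{V+\sqrt{V^2-sT}}{s}.
\end{equation}
This function is holomorphic near $\{z=0,\ c=0,\ w\neq\pm1\}$. So, for small $c$, the functions $(w,z)$ are local co-ordinates on $X_{1/2,c}$, algebraic over its function field. The orbits of $v$ are the characteristics of $dy\wedge dx-dH\wedge dw$. In other words they are the solutions of the Hamiltonian system with Hamiltonian $H$ and time $w$.

For $c=0$ we have $H=\frac{2V}s-\frac T{2V}-\frac{sT^2}{8V^3}+O(T^3)$. There is no term of degree one in $z$, so $z=0$ is an orbit, the \emph{homothetic} one. The next terms are
\begin{equation}
\label{expansion}
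\begin{aligned}
H_2&=\sum\Big(\frac{a_ix_i^2}{2s}-\frac{y_i^2}2\Big),\qquad\qquad H_3=\frac{2V_3}s,\\
H_4&=\frac{2V_4}s+\frac{|y|^2}8\sum a_ix_i^2-\frac{|x|^2|y|^2+\langle x,y\rangle^2+\langle Jx,y\rangle^2}2-\frac{s|y|^4}8.
\end{aligned}
\end{equation}

\bigskip
\section{Minimal vector fields with large holonomy}

\noindent
This section reduces minimality to a lower bound for a transcendence degree. Nothing in it is special to celestial mechanics, and its only model-theoretic input is Fact~\ref{trichotomy}.

Let $v$ be a nonzero rational vector field on an irreducible complex variety $X$ of dimension $2g+1\geq 3$, and put $K=\C(X)^{\alg}$. Suppose some polydisc in $X$ has co-ordinates $(w,z)$, algebraic over $\C(X)$, in which the orbits of $v$ are the solutions of a holomorphic Hamiltonian system with time $w$. Let $\Phi(w_0,w,z)$ be the value at time $w$ of the solution that starts from $z$ at time $w_0$. As a function of $z$ it preserves the standard symplectic form $\omega$ on $\C^{2g}$. Put
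$$\mathcal K_\ell=\C\big(w_0,w,z,\partial_z^\beta\Phi:|\beta|\leq\ell\big),\qquad \rho(\ell)=\trdeg(\mathcal K_\ell/\C).$$

\begin{definition}
We say that $v$ has \emph{large holonomy} if $\rho(\ell)$ is not $O(\ell^{2g-1})$.
\end{definition}

Restricting $\Phi$ to a smaller open set does not change $\rho$. So we can always work near a general point of the polydisc, where any finitely many given algebraic functions have holomorphic branches.

Let $\Omega$ be the $K$-vector space of differentials of $K/\C$, and $\Omega_0$ the subspace, of dimension $2g$, of forms that vanish on $v$. A subspace of $\Omega_0$ is \emph{invariant} if it is stable under the Lie derivative along $v$. This notion does not change when $v$ is multiplied by a nonzero element of $K$.

\begin{lemma}
\label{irreducible}
If $v$ has large holonomy then the only invariant subspaces of $\Omega_0$ are $0$ and $\Omega_0$.
\end{lemma}

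\begin{proof}
Any other invariant subspace is the annihilator of a field of subspaces $0\neq\mathcal E(w,z)\subsetneq\C^{2g}$ that depends algebraically on $(w,z)$ and is preserved by the flow. With $\Lambda=\partial_z\Phi$ we then have
\begin{equation}
\label{constraints}
\Lambda^*\omega=\omega,\qquad \Lambda\,\mathcal E(w_0,z)=\mathcal E(w,\Phi).
\end{equation}

Let $\ell\geq 2$. The derivations $\vartheta$ of $\mathcal K_\ell^{\alg}$ over $\mathcal K_{\ell-1}$ form a vector space of dimension $\rho(\ell)-\rho(\ell-1)$. Each is determined by the symmetric $\ell$-linear map $B=\Lambda^{-1}\vartheta(\partial_z^\ell\Phi)$. Differentiate~\eqref{constraints} $\ell-1$ times in $z$ and apply $\vartheta$. Only the terms containing $\partial_z^\ell\Phi$ survive. They say that every endomorphism $B(\xi_1,\dots,\xi_{\ell-1},\cdot)$ is infinitesimally symplectic and preserves $\mathcal E=\mathcal E(w_0,z)$.

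Hence $\omega(B(\cdot,\dots,\cdot),\cdot)$ is a symmetric $(\ell+1)$-linear form. Fix nonzero vectors $\xi\in\mathcal E$ and $\xi'\in\mathcal E^\perp$. The corresponding homogeneous polynomial of degree $\ell+1$ is killed by $\partial_\xi\partial_{\xi'}$. This operator maps the forms of degree $\ell+1$ in $2g$ variables onto those of degree $\ell-1$, so its kernel has dimension $O(\ell^{2g-2})$. Summing over $\ell$ gives $\rho(\ell)=O(\ell^{2g-1})$, a contradiction.
\end{proof}

\begin{lemma}
\label{subfields}
Suppose $v$ has large holonomy, and give $K$ the derivation $fv$, where $0\neq f\in K$. If $L$ is an algebraically closed differential field with $\C\subsetneq L\subsetneq K$, then $\trdeg(L/\C)=1$ and the derivation is not zero on $L$.
\end{lemma}

\begin{proof}
The differential of a constant in $K\setminus\C$ would span an invariant line in $\Omega_0$. So the derivation is not zero on $L$. It follows that $(K\,dL)\cap\Omega_0$ is an invariant subspace of dimension $\trdeg(L/\C)-1<2g$. By Lemma~\ref{irreducible} it is zero.
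\end{proof}

\begin{lemma}
\label{notinternal}
With the same assumptions, but allowing $L=\C$, the extension $K/L$ is not almost internal.
\end{lemma}

\begin{proof}
Suppose $F$ and $\varphi_1,\dots,\varphi_e$ witness almost internality. Here $e$ is $2g$ or $2g+1$. Passing to finitely generated differential subfields of $F$ and $FK$, we obtain varieties $Y$ and $W$ with rational vector fields, and dominant rational maps $W\to Y$ and $W\to X$ that respect the derivations. We may assume that $w$, $z$, $f$ and the $\varphi_i$ are rational on $W$.

Near a general point, which we take to lie above our polydisc, $W$ is a fibre product $X\times_BY$. Here $B$ is a curve if $e=2g$ and a point if $e=2g+1$. The $\varphi_i$ are first integrals on $W$ and give co-ordinates on the fibres of $W\to Y$. Let $W'$ be the germ, at the chosen point, of the preimage of an orbit in $Y$.

If $e=2g$ then the vector field on $B$ is nonzero by Lemma~\ref{subfields}, so $W'\to X$ is a local isomorphism. If $e=2g+1$ then some $\varphi_i$ has nonzero derivative along the $X$-component of the vector field, and hence also along its $Y$-component. In that case we replace $W'$ by its intersection with a level set of $\varphi_i$, and again $W'\to X$ is a local isomorphism.

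In both cases $W'$ is an invariant germ of a leaf of an algebraic foliation on $W$. The co-ordinate vector fields of $(w,z)$ lift to rational vector fields tangent to this foliation. So the rational functions on $W$ that are regular at our point restrict to a ring of holomorphic germs on $X$ which has finite transcendence degree and is closed under partial derivatives. This ring contains $2g$ functionally independent first integrals $\psi=(\psi_1,\dots,\psi_{2g})$ of $v$.

Now $\psi(w,\Phi)=\psi(w_0,z)$. By implicit differentiation, all $z$-derivatives of $\Phi$ of positive order are rational in the derivatives of $\psi$ at $(w,\Phi)$ and at $(w_0,z)$. Thus $\rho$ is bounded, a contradiction.
\end{proof}

The trichotomy now gives what we were after.

\begin{proposition}
\label{criterion}
Suppose $v$ has large holonomy, and give $K$ the derivation $fv$, where $0\neq f\in K$. Then $K$ is minimal over an algebraically closed differential subfield $L\supseteq\C$ with $\trdeg(L/\C)\leq 1$. If no closed form $\eta\in\Omega$ satisfies $\eta(fv)=1$, then $K/\C$ is minimal.
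\end{proposition}

\begin{proof}
Choose $L$ maximal among the algebraically closed differential fields with $\C\subseteq L\subsetneq K$. By Lemma~\ref{subfields}, $\trdeg(L/\C)\leq 1$. By Fact~\ref{trichotomy}(a) and Lemma~\ref{notinternal}, $K/L$ is minimal. If $\tau\in L\setminus\C$, then $\eta=d\tau/(fv)(\tau)$ is closed and $\eta(fv)=1$.
\end{proof}

\bigskip
\section{Holonomy of a homothetic orbit}

\noindent
We return to the $n$-body problem and fix a good central configuration. Until Proposition~\ref{large} we take $c=0$.

For $\alpha\in\mathbb N^g$ let $S^\alpha$ be the space of polynomials in $z$ that are homogeneous of degree $\alpha_i$ in $(x_i,y_i)$ for each $i$. Let $H^\alpha\in\C(w)\otimes S^\alpha$ be the corresponding component of $H$. We write $e_1,\dots,e_g$ for the standard generators of $\mathbb N^g$. With $p_i=-y_i$, differentiation along the linear system defined by $H_2$ is the operator
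$$D=\partial_w+\mathcal R+\frac{\mathcal N}s,\qquad \mathcal R=\sum p_i\partial_{x_i},\qquad \mathcal N=\sum a_ix_i\partial_{p_i}.$$
We call $H^\alpha$ \emph{exact} if $H^\alpha=D\Psi$ for some $\Psi\in\C(w)\otimes S^\alpha$.

\begin{lemma}
\label{bounds}
Suppose $\alpha=e_i+e_j+e_l$ with $i,j,l$ not all equal, or $\alpha=2e_i+2e_j$ with $i\neq j$. If $H^\alpha=D\Psi$, then the coefficient in $\Psi$ of each monomial of degree $b$ in $p$ is a polynomial in $w$ of degree less than $b$.
\end{lemma}

\begin{proof}
By~\eqref{expansion} the finite poles of $H^\alpha$ are simple. Since $\mathcal N$ is nilpotent, a finite pole of $\Psi$ would give a pole of order at least two in $D\Psi$. So $\Psi$ is polynomial in $w$.

Expand in powers of $1/w$, and give $w,x_i,p_i$ the weights $1,0,-1$. All terms of $H^\alpha$ have weight at most $-2$. The leading part $D_\infty=\partial_w+\mathcal R+w^{-2}\mathcal N$ of $D$ has weight $-1$. So if the part of $\Psi$ of highest weight has weight $u\geq 0$, it is killed by $wD_\infty$.

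On the span of $x_i$ and $wp_i$ the eigenvalues of $wD_\infty$ are $(1\pm\nu_i)/2$. Its eigenvalues in weight $u$ are therefore $u+\frac12(3\pm\nu_i\pm\nu_j\pm\nu_l)$ in the first case. In the second case they are $u+2+\epsilon\nu_i+\epsilon'\nu_j$ with $\epsilon,\epsilon'\in\{0,\pm1\}$. By Definition~\ref{good}(a) none of these is zero. Hence all terms of $\Psi$ have negative weight.
\end{proof}

\begin{lemma}
\label{cubic}
If $\alpha=e_i+e_j+e_l$ with $i,j,l$ not all equal, and $H^\alpha$ is exact, then $H^\alpha=0$.
\end{lemma}

\begin{proof}
Let $H^\alpha=D\Psi$. By Lemma~\ref{bounds}, $\Psi=\Psi_1+\Psi_2+\Psi_3$, where $\Psi_b$ has degree $b$ in $p$ and $\Psi_1$ does not depend on $w$. As $H^\alpha$ does not involve $p$, we get
$$\frac{\mathcal N\Psi_1}s=H^\alpha,\quad \mathcal N\Psi_2=0,\quad \partial_w\Psi_2+\mathcal R\Psi_1+\frac{\mathcal N\Psi_3}s=0,\quad \partial_w\Psi_3+\mathcal R\Psi_2=0.$$
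The $a_i$ are nonzero, so by the representation theory of $\mathfrak{sl}_2$, $\mathcal N$ is injective on cubic forms of degree two in $p$, and $\mathcal R$ is injective on cubic forms of degree one in $p$. Thus $\Psi_2=0$, and so $\Psi_3$ does not depend on $w$. The third equation then forces $\mathcal R\Psi_1=0$. Hence $\Psi_1=0$ and $H^\alpha=0$.
\end{proof}

\begin{lemma}
\label{quartic}
If $\alpha=2e_i+2e_j$ with $i\neq j$, and $H^\alpha$ is exact, then~\eqref{coupling} holds.
\end{lemma}

\begin{proof}
Say $(i,j)=(1,2)$. Put $Q_i=x_i^2$, $R_i=x_ip_i$ and $P_i=p_i^2$, so that
$$DQ_i=2R_i,\qquad DR_i=P_i+a_iQ_i/s,\qquad DP_i=2a_iR_i/s.$$
By~\eqref{expansion} there is a constant $b$ such that
\begin{multline*}
H^\alpha=\frac bsQ_1Q_2+\Big(\frac{a_2}8-\frac{1+J_{12}^2}2\Big)P_1Q_2+\Big(\frac{a_1}8-\frac{1+J_{12}^2}2\Big)Q_1P_2\\
-(1-J_{12}^2)R_1R_2-\frac s4P_1P_2.
\end{multline*}
Let $H^\alpha=D\Psi$. The involution $(w,p)\mapsto(-w,-p)$ fixes $H^\alpha$ and anticommutes with $D$, so we may take $\Psi$ to be odd. By Lemma~\ref{bounds},
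\begin{multline*}
\Psi=\beta_1R_1Q_2+\beta_2Q_1R_2+w(\gamma_1P_1Q_2+\gamma_2Q_1P_2+\gamma_3R_1R_2)\\
+f_1P_1R_2+f_2R_1P_2+wf_3P_1P_2
\end{multline*}
with $\beta_i,\gamma_i\in\C$ and $f_i\in\C+\C s$. Apart from that of $Q_1Q_2$, and up to exchanging the indices $1$ and $2$, the coefficients of $D\Psi$ are as follows:
$$\begin{array}{ll}
R_1Q_2:& w(2a_1\gamma_1+a_2\gamma_3)/s\\
P_1Q_2:& \beta_1+\gamma_1+a_2f_1/s\\
R_1R_2:& 2\beta_1+2\beta_2+\gamma_3+2(a_1f_1+a_2f_2)/s\\
P_1R_2:& w(2\gamma_1+\gamma_3)+f_1'+2a_2wf_3/s\\
P_1P_2:& f_1+f_2+(wf_3)'.
\end{array}$$
Compare these with $H^\alpha$. The second and fourth lines show that $f_i=\epsilon_is$ for constants $\epsilon_1,\epsilon_2,\epsilon_3$. The fifth line is then $(\epsilon_1+\epsilon_2+3\epsilon_3)s+2\epsilon_3$, so $\epsilon_3=0$ and $\epsilon_1+\epsilon_2=-\frac14$. Write $\gamma_3=2a_1a_2u$. The first and fourth lines give
$$\gamma_1=-a_2^2u,\quad \gamma_2=-a_1^2u,\quad \epsilon_1=a_2(a_2-a_1)u,\quad \epsilon_2=a_1(a_1-a_2)u.$$
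In particular $(a_1-a_2)^2u=-\frac14$.

Finally, subtract from the coefficient of $R_1R_2$ twice the sum of those of $P_1Q_2$ and $Q_1P_2$. For $H^\alpha$ the result is $1+3J_{12}^2-\frac14(a_1+a_2)$. For $D\Psi$ it is
$$\gamma_3-2\gamma_1-2\gamma_2+2(a_1-a_2)(\epsilon_1-\epsilon_2)=\frac{a_1+a_2}2-\frac{a_1^2+a_1a_2+a_2^2}{2(a_1-a_2)^2}.$$
Equating the two gives~\eqref{coupling}.
\end{proof}

Following the solutions near $z=0$ around loops in $\C\setminus\{\pm1\}$ based at $w=0$ produces a group $\Gamma$ of germs of symplectic maps of $(\C^{2g},0)$. Let $G_\ell$ be the Zariski closure of $\Gamma$ in the algebraic group of $\ell$-jets of such maps.

\begin{lemma}
\label{linear}
$G_1=\SL_2(\C)^g$.
\end{lemma}

\begin{proof}
The linear system is the direct sum of the equations $(w^2-1)x_i''=a_ix_i$. For each of them the local monodromies at $\pm1$ are unipotent, and non-trivial since $a_i\neq 0$. The monodromy at infinity has trace $-2\cos\pi\nu_i\neq 2$. So the two unipotents have no common eigenvector, and they generate a Zariski dense subgroup of $\SL_2$.

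Thus $G_1$ is connected and maps onto each factor of $\SL_2^g$. If it were a proper subgroup, then by Goursat's lemma for its Lie algebra two of the $g$ two-dimensional representations would be isomorphic. This would give $\cos\pi\nu_i=\cos\pi\nu_j$ for some $i\neq j$, contrary to Definition~\ref{good}(a).
\end{proof}

Identify the Lie algebra of $\ker(G_\ell\to G_{\ell-1})$ with a space $\mathfrak h_{\ell+1}$ of homogeneous Hamiltonians of degree $\ell+1$. The maps $G_\ell\to G_{\ell-1}$ are surjective, so $\mathfrak h=\bigoplus_{d\geq 2}\mathfrak h_d$ is closed under the Poisson bracket and stable under $G_1$. The $S^\alpha$ are pairwise non-isomorphic irreducible $G_1$-modules. Hence there is a set $\mathcal A\subseteq\mathbb N^g$, containing each $2e_i$, such that
\begin{equation}
\label{dimension}
\mathfrak h=\bigoplus_{\alpha\in\mathcal A}S^\alpha,\qquad \dim G_\ell=\sum_{\alpha\in\mathcal A,\ |\alpha|\leq\ell+1}\ \prod_i(\alpha_i+1).
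\end{equation}

\begin{lemma}
\label{mixed}
For every partition of $\{1,\dots,g\}$ into two nonempty parts, there is $\alpha\in\mathcal A$ whose support meets both parts, and such that $|\alpha|=3$ or $\alpha=2e_i+2e_j$.
\end{lemma}

\begin{proof}
Call $\alpha$ \emph{mixed} if its support meets both parts. There are no mixed terms in $H_2$. If $H^\alpha\neq 0$ for some mixed $\alpha$ with $|\alpha|=3$, choose such an $\alpha$. Otherwise, using Definition~\ref{good}(b), choose a mixed $\alpha=2e_i+2e_j$ for which~\eqref{coupling} fails. In either case $H$ has no mixed terms of degree less than $d:=|\alpha|$, and $H^\alpha$ is not exact, by Lemmas~\ref{cubic} and~\ref{quartic}. We show that $\alpha\in\mathcal A$.

Let $\Lambda_w$ be the flow of $H_2$ from time $0$ to time $w$. The flow of the unmixed part of $H$ is a product of two maps, one for each part of the partition. By variation of constants, the $(d-1)$-jet of the flow of $H$ is that of this product, preceded by the time-one map of a mixed Hamiltonian of degree $d$. The $S^\alpha$-component of that Hamiltonian is
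$$I_w(z)=\int_0^wH^\alpha(w',\Lambda_{w'}z)\,dw'.$$
So $G_{d-1}$ lies in the semidirect product of the group of jets of product maps with the vector group of mixed Hamiltonians of degree $d$. Taking the $S^\alpha$-component defines an algebraic cocycle $\chi:G_{d-1}\to S^\alpha$, for the action through $G_1$.

Suppose $\alpha\notin\mathcal A$. On the unipotent group $\ker(G_{d-1}\to G_1)$ the cocycle $\chi$ is an equivariant homomorphism. It vanishes there, because $S^\alpha$ is not a composition factor of the Lie algebra of that group. So $\chi$ factors through the reductive group $G_1$, and is a coboundary. That is, there is $f\in S^\alpha$ with $\chi(\phi)=f\circ d\phi_0-f$ for all $\phi\in G_{d-1}$.

Continuation around a loop with holonomy $\phi$ replaces $\Lambda_w$ by $\Lambda_w\circ d\phi_0$, and $I_w$ by $I_w\circ d\phi_0+\chi(\phi)$. Hence $\Psi=(I_w+f)\circ\Lambda_w^{-1}$ is single-valued on $\C\setminus\{\pm1\}$. The linear system has regular singularities, so $\Psi$ has moderate growth and is rational in $w$. But $D\Psi=H^\alpha$ by construction, a contradiction.
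\end{proof}

\begin{lemma}
\label{growth}
There is $\epsilon>0$ such that $\dim G_\ell\geq\epsilon\ell^{2g}$ for all large $\ell$.
\end{lemma}

\begin{proof}
If $\alpha,\beta\in\mathcal A$ and $\alpha_i,\beta_i\geq 1$, then $\alpha+\beta-2e_i\in\mathcal A$, because
$$\{x^\alpha,x^{\beta-e_i}y_i\}=\alpha_ix^{\alpha+\beta-2e_i}.$$
Call $i\neq j$ adjacent if $2e_i+2e_j\in\mathcal A$. If $\alpha=e_i+e_j+e_l\in\mathcal A$ with $i\neq j$, then $2\alpha-2e_l\in\mathcal A$, so $i$ and $j$ are adjacent. By Lemma~\ref{mixed} the adjacency graph is therefore connected.

If $\beta\in\mathcal A$, $\beta_i\geq 1$ and $j$ is adjacent to $i$, then $\beta+2e_j\in\mathcal A$. Starting from $2e_1$ we reach $(2,\dots,2)$. As $g\geq 2$, we then reach every $\alpha$ whose entries are all positive and even. The estimate now follows from~\eqref{dimension}.
\end{proof}

\begin{proposition}
\label{large}
The vector field $v$ on $X_{1/2,c}$ has large holonomy for $c=0$, and for all but countably many $c$ near $0$.
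\end{proposition}

\begin{proof}
The flow $\Phi(w_0,w,z;c)$ of~\eqref{hamiltonian} is holomorphic on a polydisc about the origin. Let $Z_\ell(c)$ be the Zariski closure of the analytic curve
$$w\mapsto\big(\partial_z^\beta\Phi(0,w,0;c)\big)_{|\beta|\leq\ell}.$$
On $X_{1/2,c}$ we have $\rho(\ell)\geq\dim Z_\ell(c)$. Polynomial identities survive analytic continuation, so $Z_\ell(0)$ contains the $\ell$-jets of all elements of $\Gamma$. Hence $\dim Z_\ell(0)\geq\dim G_\ell$.

Each value of the affine Hilbert function of $Z_\ell(c)$ is the rank of a finite family of functions of $w$ that depend holomorphically on $c$. Outside the zeros of a suitable minor of their Taylor coefficients, this rank is at least its value at $c=0$. So for all but countably many $c$ we have $\dim Z_\ell(c)\geq\dim Z_\ell(0)$ for every $\ell$. Now apply Lemma~\ref{growth}.
\end{proof}

\bigskip
\section{Irreducibility of the planar $n$-body problem}

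\noindent
It remains to find good central configurations. Lagrange's equilateral triangle is resonant for some masses, for instance equal ones. We avoid this by multiplying one of its sides by a cube root of unity.

\begin{lemma}
\label{triangle}
Any three positive masses have a good central configuration.
\end{lemma}

\begin{proof}
Rescaling and renumbering, we may assume that $m_1+m_2+m_3=1$ and that $m_1$ is the smallest mass. Put $\zeta=e^{2\pi i/3}$, $M=m_2m_3$ and $M'=m_1(m_2+m_3)$. Then $0<M'\leq 2M\leq\frac12$. Let $q_*$ be a triangle with $r_{12}=r_{13}=1$ and $r_{23}=\zeta$. We have $|q_*|^2=\zeta^2M+M'\neq 0$. Since every $r_{ij}^3$ equals $1$, the configuration is central.

Let $\mathcal P$ be the self-adjoint operator associated with the quadratic form
$$\xi\mapsto\sum_{i<j}m_im_j\Big(\frac{(q_i-q_j)\cdot(\xi_i-\xi_j)}{r_{ij}}\Big)^2.$$
The Hessian of $U$ at $q_*$ is $3\mathcal P-1$. The nonzero eigenvalues of $\mathcal P$ are those of the Gram matrix of the three weighted linear forms in this sum. That matrix has diagonal entries $m_i+m_j$ and off-diagonal entries $\sqrt{m_jm_l}\cos\theta_i$, where $\{i,j,l\}=\{1,2,3\}$ and $\theta_i$ is the angle at the $i$th body. Its trace is $2$, and its principal minors of size two add up to $1+\sum_im_jm_l\sin^2\theta_i$.

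Now $\mathcal Pq_*=q_*$ and $\mathcal PJq_*=0$. The law of cosines gives $2\cos\theta_1=2-\zeta^2$ and $2\cos\theta_2=2\cos\theta_3=\zeta$. So the eigenvalues of $\mathcal P$ on $E$ are $(1\pm\kappa)/2$, where
$$1-\kappa^2=4\sum_im_jm_l\sin^2\theta_i=(4\zeta^2-\zeta)M+(4-\zeta^2)M'.$$
Thus $a_{1,2}=3\pm3\kappa$ and $\nu_{1,2}^2=13\pm12\kappa$, and
\begin{equation}
\label{imaginary}
0<\im\kappa^2=\tfrac{\sqrt3}2(5M-M')<2.
\end{equation}

In particular neither $\nu_i$ is real. If $\nu_1\pm\nu_2$ were an integer then, as $\nu_1^2+\nu_2^2=26$, the number $(\nu_1\nu_2)^2=169-144\kappa^2$ would be real, which it is not. Suppose that $2\nu_i\pm\nu_j$ is an odd integer $N$, where $i\neq j$. Then $5\nu_i=2N\pm\sqrt{130-N^2}$. This is not real, so $|N|\geq 13$ and
$$25\nu_i^2=3N^2+130\pm4\sqrt{-1}\,N\sqrt{N^2-130}.$$
The real and imaginary parts of $\pm\kappa=(\nu_i^2-13)/12$ then both exceed $1$ in absolute value, contradicting~\eqref{imaginary}. This proves condition~(a).

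As $\dim E=2$ we have $J_{12}^2=1$. So~\eqref{coupling} reads $4=\frac92-\frac{3+\kappa^2}{8\kappa^2}$, that is, $\kappa^2=1$. This is false by~\eqref{imaginary}, which proves condition~(b).
\end{proof}

\begin{lemma}
\label{collinear}
Any $n\geq 4$ masses that are algebraically independent over $\Q$ have a good central configuration.
\end{lemma}

\begin{proof}
Goodness is preserved by automorphisms of $\C$. So it is enough to treat the masses in some nonempty open set, and for this we use real collinear configurations.

Given positions $\xi_1<\dots<\xi_n$ on a line, define an operator $\mathcal B$ on $\mathbb R^n$ by
$$(\mathcal B\eta)_i=\sum_{j\neq i}m_j\frac{\eta_i-\eta_j}{|\xi_i-\xi_j|^3}.$$
Its eigenvalues are non-negative. The configuration is central when $\xi-\mathcal B\xi=0$. The Jacobian of this equation is $1+2\mathcal B$, which is invertible, even if one mass is zero. Hence solutions are algebraic over the masses and persist when the masses are perturbed. The Hessian of $U$ is $2\mathcal B$ along the line and $-\mathcal B$ across it.

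Given such a configuration, there is a unique $\xi'>\xi_n$ at which the increasing function $\phi(\xi')=\xi'-\sum m_j(\xi'-\xi_j)^{-2}$ vanishes. Put $\Delta=\sum m_j(\xi'-\xi_j)^{-3}$ and $\mu_k=(3^k-1)/2$. We claim that positive masses can be chosen so that the eigenvalues of $\mathcal B$ are arbitrarily close to $\mu_0,\dots,\mu_{n-1}$ and $\Delta$ is arbitrarily close to $\mu_n$.

For one body take $m_1=1$, $\xi_1=0$ and $\xi'=1$. For the inductive step put a body of mass zero at $\xi'$, and then perturb its mass to $\epsilon>0$. At $\epsilon=0$ the new operator is block triangular, and its eigenvalues are the old ones together with $\Delta$. Let $\phi_\epsilon$ be the function $\phi$ formed from the first $n$ bodies in their perturbed positions. Then $\phi_\epsilon(\xi_{n+1})=0$ and $\phi_\epsilon'>1$, and the new point $\xi''$ solves $\phi_\epsilon(\xi'')=\epsilon(\xi''-\xi_{n+1})^{-2}$. As $\epsilon\to0$ it follows that $\xi''\to\xi'$ and
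$$\epsilon(\xi''-\xi_{n+1})^{-3}\to\phi'(\xi')=1+2\Delta.$$
So the new value of $\Delta$ tends to $3\Delta+1$. Since $\mu_{k+1}=3\mu_k+1$, the claim follows.

The eigenvalues $\mu_0=0$ and $\mu_1=1$ belong to translations and to $q_*$, $Jq_*$. Every other eigenvalue $\mu$ of $\mathcal B$ contributes a longitudinal mode with $a=2+4\mu$ and a transverse mode with $a=2-2\mu<0$, and $J$ exchanges the two. In the limit the numbers $\nu_i^2$ are
$$1+8\cdot3^k\quad\text{and}\quad 13-4\cdot3^k\qquad(2\leq k\leq n-1).$$
These are distinct odd integers. None is a square, since $j(j+1)=2\cdot3^k$ forces $k\leq1$. So each limiting $\nu_i$ is an odd multiple of the square root of a squarefree integer other than $1$. Square roots of distinct squarefree integers are linearly independent over $\Q$. Hence a sum as in Definition~\ref{good}(a) can be an integer only if it is zero. For two terms this is excluded by distinctness, and for one or three terms by parity. Thus condition~(a) holds at the limit, and therefore near it.

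For two transverse modes, the left side of~\eqref{coupling} is $1$ and the right side is negative. For the two modes coming from one $\mu$, the left side is $4$. Their $a$'s have opposite signs, so the right side exceeds $\frac34(4+2\mu)-\frac12>4$. These edges already connect the graph, which gives condition~(b).
\end{proof}

\begin{theorem}
\label{main}
Suppose that $n=3$, or that $n\geq 4$ and the masses are algebraically independent. Suppose that $h\neq0$, and that $hc^2$ is zero or transcendental over $k_0$. Let $K=\C(X_{h,c})^{\alg}$.
\begin{itemize}
\item[(a)]
With the derivation $v$, the extension $K/\C$ is minimal.
\item[(b)]
Give $K$ the derivation $fv$, for any nonzero $f\in K$. There is no tower of differential fields $\C=F_0\subseteq F_1\subseteq\dots\subseteq F_N$ with $K\subseteq F_N$ in which each step is strongly normal or has transcendence degree less than $4n-8$.
\end{itemize}
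\end{theorem}

\begin{proof}
By Lemmas~\ref{triangle} and~\ref{collinear} there is a good central configuration. Normalise as in Section~\ref{preliminaries}, so that $h=\frac12$ and $c$ is zero or transcendental over $k_0$. Both assertions are invariant under automorphisms of $\C$ over $k_0$. By Proposition~\ref{large} we may therefore assume that $v$ has large holonomy on $X_{1/2,c}$, as it does on $X_{1/2,0}$.

For~(a), by Proposition~\ref{criterion} we need only rule out a closed form $\eta$ with $\eta(v)=1$. Such a form has zero Lie derivative along $v$. By Lemma~\ref{irreducible} no nonzero form in $\Omega_0$ has this property. So at most one form takes the value $1$ on $v$ and has zero Lie derivative.

On $X_{1/2,0}$ consider $\eta_0=2\,d\langle q,\dot q\rangle-\langle\dot q,dq\rangle$. We have $\eta_0(v)=|\dot q|^2-2U=1$, and $v$ lies in the kernel of $d\eta_0$. So $\eta_0$ is the unique form in question. It is not closed, and this settles the case $c=0$.

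Let $c$ be transcendental and suppose that $\eta$ exists. Being unique, it is fixed by all automorphisms of $K$ over $k_0(c)(X_{1/2,c})$ that stabilise $\C$. So $\eta$ is a rational relative $1$-form on the family of the $X_{1/2,c}$ over the $c$-line. Write $\eta=c^{-u}\eta'$ with $\eta'$ regular and nonzero at the generic point of $X_{1/2,0}$. Then $\eta'(v)=c^u$, so $u\geq 0$, and the restriction of $\eta'$ to $X_{1/2,0}$ is closed. If $u>0$ it spans an invariant line in $\Omega_0$, contrary to Lemma~\ref{irreducible}. If $u=0$ it contradicts the previous paragraph. This proves~(a).

For~(b), let $L$ be given by Proposition~\ref{criterion}. Then $K/L$ is minimal of transcendence degree $e\geq 4n-8\geq 4$. Given a tower, let $i$ be least such that $K$ is algebraic over $LF_{i+1}$. Over $(LF_i)^{\alg}$ the field $K$ still generates a minimal extension of transcendence degree $e$. So $\trdeg(F_{i+1}/F_i)\geq e$, and this step must be strongly normal. But then that minimal extension is almost internal, which is impossible as $e\geq 2$.
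\end{proof}

Call a motion \emph{general} if the co-ordinates of $q_i-q_n$ and $\dot q_i-\dot q_n$, for $i<n$, are algebraically independent over $k_0$ at $t=0$. Almost every real motion is general. We identify a motion with the germ $y(t)$ of its image in $X_{h,c}$.

\begin{corollary}
\label{motions}
Let the masses be as in Theorem~\ref{main}.
\begin{itemize}
\item[(a)]
Let $r_{ij}(t)$ be a mutual distance in a general motion, and $F\supseteq\C$ a differential field. Either $r_{ij}$ is algebraic over $F$, or it satisfies no algebraic differential equation over $F$ of order less than $4n-7$.
\item[(b)]
Let $y_1,\dots,y_s$ be general motions, and $k$ the algebraic closure of the field generated by the masses, energies and angular momenta. Suppose the $y_i$ are pairwise independent over $k$. Then
$$\trdeg\big(F(y_1,\dots,y_s)/F\big)=s(4n-7)$$
for every differential field $F\supseteq k$ over which no $y_i$ is algebraic.
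\end{itemize}
\end{corollary}

\begin{proof}
For a general motion $y$, the number $hc^2$ is transcendental over $k_0$. The point $y(0)$, and hence the germ $y$, is generic in $X_{h,c}$ over $k_0(h,c)^{\alg}$. Minimality is unaffected by independent extension of an algebraically closed base. So by Theorem~\ref{main}(a), $y$ generates a minimal extension of $k_0(h,c)^{\alg}$. As $y$ is not constant, it has transcendence degree $4n-7$ over $\C$ as well. As $r_{ij}$ is not constant, minimality makes $y$ algebraic over $\C(r_{ij},\dot r_{ij},\ddot r_{ij},\dots)$. Part~(a) follows.

For~(b), take an infinite sequence of copies of $(y_1,\dots,y_s)$ that are conjugate and independent over $F^{\alg}$. Each entry has transcendence degree $4n-7$ over $F$, so all the entries of all the copies are pairwise independent over $k$. By Fact~\ref{trichotomy}(b) they are independent over $k$. A type over $F^{\alg}$ whose Morley sequence is independent over $k$ does not fork over $k$, and this is the assertion.
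\end{proof}

Part~(b) is the counterpart of essential saturation in~\cite{mmt}: relations among general motions come from pairs, and they are defined over a countable field.

\begin{remark}
Equation~\eqref{coupling} does hold for $(a_1,a_2,J_{12}^2)=(6,0,1)$. This is the limit $\kappa=1$ of Lemma~\ref{triangle}, in which two masses vanish and the system splits into two Kepler problems. In general, algebraic independence of the masses was used only to find a good central configuration. So the theorem applies to any masses for which Definition~\ref{good} can be checked.
\end{remark}

Three questions are not settled here. We have not treated the spatial problem, where the homothetic orbits lie on a degenerate level of the angular momentum. The theorem leaves out countably many values of $hc^2$ and, for $n\geq 4$, a null set of masses. Finally, we have not determined which pairs of general motions are dependent.

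\end{document}
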